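# The exact quantization condition for local $\mathbb P^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the spectrum of the quantized mirror curve $e^x+e^y+e^{-x-y}$ of local $\mathbb P^2$ for every $\hbar>0$. This proves the exact quantization condition conjectured for this operator by Wang, Zhang and Huang. The method is a quantum version of the tropical evaluation of oscillatory integrals by Fang, Wang and Zhou.

## 1. Introduction

On $L^2(\mathbb R,dx)$ let $y=-i\hbar\,\partial_x$ and
$$W=e^x+e^y+e^{-x-y}.$$
Let $O_\hbar$ be the Friedrichs extension of $W$ from the span $\mathcal D$ of the Hermite functions. Denote its eigenvalues by $\lambda_0(\hbar)\le\lambda_1(\hbar)\le\cdots$. Put
$$q^s=e^{is\hbar},\qquad \theta=\frac{2\pi}{\hbar},\qquad \tilde\hbar=\frac{4\pi^2}{\hbar},\qquad \zeta_\hbar=\zeta(2)+\frac{\hbar^2}{24}.$$
A tilde indicates that $\hbar$ is replaced by $\tilde\hbar$. We call $\hbar$ *Diophantine* if $\theta$ is irrational and not a Liouville number.

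Let $\operatorname{ct}$ denote the coefficient of $1$ in the basis $e^{kx+jy}$. The quantum mirror map is
$$t_\hbar(\lambda)=3\log\lambda-3\sum_{k\ge1}\frac{\operatorname{ct}W^k}{k\lambda^k}.\tag{1.1}$$
Let $M_d$ be the moduli space of stable one-dimensional sheaves on $\mathbb P^2$ of degree $d$ and Euler characteristic $1$. It is smooth and projective of dimension $d^2+1$. Define
$$P_d(q)=\sum_j b_{2j}(M_d)\,q^{\,j-(d^2+1)/2},\qquad f(t,\hbar)=\frac32\sum_{d,w\ge1}(-1)^{d(w-1)}\frac dw\,\frac{P_d(q^w)}{\sin(w\hbar/2)}\,e^{-dwt},$$
$$N(t,\hbar)=\frac{t^2/2-3\zeta_\hbar}{2\pi\hbar}+\frac{f(t,\hbar)+f(\theta t,\tilde\hbar)}{2\pi}.\tag{1.2}$$
Up to normalization, $f$ is the derivative of the instanton part of the Nekrasov–Shatashvili (NS) free energy.

Building on the topological string/spectral theory conjecture of Grassi, Hatsuda and Mariño [GHM], Wang, Zhang and Huang [WZH, (2)–(6)] conjectured in 2015 that the spectrum is given by $N(t_\hbar(\lambda),\hbar)=n+\frac12$. Their formula contains the diagonal character of the refined Gopakumar–Vafa invariants. We use the sheaf-theoretic definition of these invariants [HST], for which that character is $P_d$.

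Put $t_*(\hbar)=\max\{t_\hbar(3),\ \theta^{-1}t_{\tilde\hbar}(3)\}$.

**Theorem.**

(a) *For Diophantine $\hbar$, both series in (1.2) converge absolutely for $t>t_*(\hbar)$. The function $N$ extends continuously to all $\hbar>0$ and $t>t_*(\hbar)$, and is real-analytic in $t$.*

(b) *For every $\hbar>0$ and every $n\ge0$, the number $t_n=t_\hbar(\lambda_n(\hbar))$ exceeds $t_*(\hbar)$ and satisfies*
$$N(t_n,\hbar)=n+\tfrac12 .$$

(c) *The point $t_n$ is the only point of $(t_*,\infty)$ at which $N-n-\frac12$ changes sign. For Diophantine $\hbar$ it is the only zero.*

(d) *The spectra at $\hbar$ and $\tilde\hbar$ are related by $t_{\tilde\hbar}(\lambda_n(\tilde\hbar))=\theta\,t_n$.*

In particular all eigenvalues are simple, and for some $c=c(\hbar)>0$,
$$\log\lambda_n=\tfrac13\sqrt{4\pi\hbar\,(n+\tfrac12)+\pi^2+\hbar^2/4}+O(e^{-c\sqrt n}).$$
We do not prove the stronger conjecture of [GHM] on the Fredholm determinant.

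### Previous results

- Kashaev and Mariño [KM] found the kernel of $O_\hbar^{-1}$ and proved that it is of trace class.
- Laptev, Schimmer and Takhtajan [LST] proved the leading Weyl law. To my knowledge, this was the best eigenvalue asymptotic for general $\hbar$.
- At the single value $\hbar=2\pi$, Doran, Kerr and Sinha Babu [DKS] proved that the solutions of the quantization condition are eigenvalues and account for "almost all" eigenvalues.
- Kashaev and Sergeev [KS] obtained spectral equations for non-real $\hbar$.
- At the level of formal series, the quantum curve has been related to enumerative invariants in [GRZZ] and [GZ]. A proof that the WKB quantum periods give the NS free energy has been announced [Sem]. These results do not concern the $L^2$ spectrum.

The theorem covers every eigenvalue at every real $\hbar>0$. Even at $\hbar=2\pi$ it removes the "almost all" from [DKS].

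### Method

Fang, Wang and Zhou [FWZ], following [AGIS], compute $\int e^{-W}\Omega$ in a chamber of a scattering diagram by replacing the level sets of $W$ with a tropical polygon. Each corner contributes
$$\zeta(2)=\int_{\mathbb R}\log(1+e^{-|s|})\,ds .$$
After quantization a corner contributes $\zeta_\hbar$. We use this twice.

First, we build solutions along the edges of the tropical triangle and continue them through the three corners. A scattering diagram computes the correction $f$ (§§3–5). Second, we apply the corner computation to $\operatorname{Tr}e^{-\beta O_\hbar}$, the quantum oscillatory integral. The resulting bound leaves no room for a further eigenvalue (§§6–7).

Multiplying a solution by its modular dual and cancelling poles are ideas from [F, Sc, KS]. Wall structures are used to compute periods in [GRZZ, vGS].

## 2. Preliminaries

### 2.1. The operator

Write $(x_1,x_2,x_3)=(x,y,-x-y)$.

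**Lemma 2.1.** *The space $\mathcal D$ is a core for each $e^{x_j/2}$. The quadratic form of $O_\hbar$ is $\sum_j\|e^{x_j/2}\psi\|^2$, with domain $\mathcal Q=\bigcap_j\operatorname{Dom}e^{x_j/2}$. The spectrum is discrete, $\lambda_0>3$, and each $\lambda_n$ is continuous in $\hbar$.*

*Proof.* Rescale so that each $x_j$ is $\sqrt\hbar$ times a fixed operator. Apply the Bargmann transform $\psi\mapsto\hat\psi$, which maps $\mathcal D$ onto the polynomials. For a real linear form $\ell$ in $x,y$, the image of $|\hat\psi|^2e^{-|z|^2}d^2z$ under $\ell$ is the spectral measure of $\ell$ convolved with a Gaussian. Hence
$$\|e^{\ell/2}\psi\|^2=c_\ell\int e^{\ell(z)}|\hat\psi(z)|^2e^{-|z|^2}d^2z,$$
where $c_\ell>0$ is continuous in $\ell$. So each norm in question has a weight $\mathsf w(z)e^{-|z|^2}$, with $\mathsf w$ a positive combination of exponentials of linear forms.

For $\frac12\le r<1$ we have $\mathsf w(z/r)e^{-|z|^2/r^2}\le C\,\mathsf w(z)e^{-|z|^2}$. Therefore $\hat\psi(rz)\to\hat\psi(z)$ in the weighted norm as $r\to1$. Each dilate is square integrable against $e^{-r^2|z|^2}$, so it is the limit of its Taylor polynomials. This proves the first two claims.

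The weight of $\mathcal Q$ tends to infinity, locally uniformly in $\hbar$. So form-bounded sets are precompact in $L^2$, and the spectrum is discrete. Min–max on $\mathcal D$ gives upper semicontinuity of $\lambda_n$. Precompactness and Fatou's lemma give lower semicontinuity. Finally, $\lambda_0>3$ because $e^s>1+s$ for $s\ne0$ and $\sum x_j=0$. ∎

### 2.2. The mirror map

Put
$$A(z)=\sum_{k\ge1}\frac{(3k)!}{k!^3}\frac{z^k}{k},\qquad B(z)=3\sum_{k\ge1}\frac{(3k)!}{k!^3}\frac{z^k}{k}\sum_{j=k+1}^{3k-1}\frac1j,$$
and $t_c=\log27-A(1/27)\approx2.91$.

The number $\operatorname{ct}W^k$ vanishes unless $k=3j$. In that case it is a sum of $(3j)!/j!^3$ phases, and it is real because reversing a word conjugates its phase. Hence (1.1) converges for $|\lambda|\ge3$ and is jointly continuous in $(\lambda,\hbar)$. Moreover
$$\operatorname{Re}t_\hbar(\lambda)\ge 3\log|\lambda|-A(|\lambda|^{-3})\ge t_c,$$
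and the last inequality is strict for $|\lambda|>3$.

The functional $\operatorname{ct}$ is a state on the rotation $C^*$-algebra, in which $\|W\|\le3$. So $t_\hbar'(\lambda)=3\operatorname{ct}(\lambda-W)^{-1}>0$ for $\lambda>3$.

### 2.3. The quantum dilogarithm

For $|\operatorname{Im}s|<\pi+\hbar/2$ let
$$\log\Phi(s)=-\int_{\mathbb R+i0}\frac{e^{-is\xi}}{4\sinh(\hbar\xi/2)\sinh(\pi\xi)}\frac{d\xi}{\xi}.$$
Thus $\Phi(s)=\Phi_b(s/2\pi b)^{-1}$, where $\Phi_b$ is Faddeev's function and $\hbar=2\pi b^2$. It is standard [F; AK, Appendix A] that $\Phi$ extends meromorphically, has modulus one on $\mathbb R$, and satisfies
$$\frac{\Phi(s+i\hbar/2)}{\Phi(s-i\hbar/2)}=1+e^s,\qquad \frac{\Phi(s+i\pi)}{\Phi(s-i\pi)}=1+e^{\theta s},\qquad \Phi(s)\Phi(-s)=e^{-\frac i\hbar\left(s^2/2+\zeta_\hbar\right)}.\tag{2.1}$$
Shift the contour to $\mathbb R+i\delta$, with $0<\delta<\min(1,\theta)$, and use the first identity. This gives
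$$|\log\Phi(s)|\le C(1+|\operatorname{Im}s|)\,e^{\delta\operatorname{Re}s}\qquad(\operatorname{Re}s\le-1),\tag{2.2}$$
locally uniformly in $\hbar$.

For Diophantine $\hbar$, the function
$$\mathbb E(z)=\exp\sum_{w\ge1}\frac{(-1)^{w-1}z^w}{w(q^{w/2}-q^{-w/2})}$$
is holomorphic and nowhere zero in $|z|<1$. Conjugating its coefficients gives
$$\mathbb E(z)^{-1}=\sum_{j\ge0}\frac{q^{j^2/2}z^j}{(q;q)_j},\qquad (q;q)_j=\prod_{k=1}^j(1-q^k).\tag{2.3}$$
Summing the residues of the integral gives
$$\Phi(s)=\mathbb E(e^s)\,\tilde{\mathbb E}(e^{\theta s})\qquad(\operatorname{Re}s<0).\tag{2.4}$$

### 2.4. Proof of part (a)

We use two known facts. The genus-zero Gopakumar–Vafa invariant of local $\mathbb P^2$ in degree $d$ is $(-1)^{d-1}P_d(1)$; see [B2] and the references there. The local mirror theorem [LLY, CKYZ] then states that
$$f_0(Q):=3\sum_{d,w\ge1}(-1)^{d(w-1)}\frac{d\,P_d(1)}{w^2}Q^{dw}=B(z)-\tfrac12A(z)^2,\qquad Q=ze^{A(z)}.\tag{2.5}$$

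The series $g(Q)=\sum dP_d(1)Q^d$ has nonnegative coefficients. By Möbius inversion its radius of convergence $Q_0$ is positive. Suppose $Q_0<e^{-t_c}$. Then $f_0-3g$ is holomorphic for $|Q|<\sqrt{Q_0}$. Also $f_0$ continues analytically along $[0,e^{-t_c})$, because $dQ/dz>0$ on $[0,1/27)$. So $g$ continues past $Q_0$, contradicting Pringsheim's theorem. Therefore
$$\sum_d d\,P_d(1)e^{-dt}<\infty\qquad(t>t_c).\tag{2.6}$$

Since $|P_d(q^w)|\le P_d(1)$, the series $f(t,\hbar)$ converges absolutely for Diophantine $\hbar$ and $\operatorname{Re}t>t_c$. If $t>t_*$, then $\min(t,\theta t)>t_c$. By (2.4) (compare [LV]),
$$f(t,\hbar)+f(\theta t,\tilde\hbar)=3i\sum_{d,j}(-1)^{d-1}d\,b_{2j}(M_d)\,\log\Phi\Big(-dt+i\big(j-\tfrac{d^2+1}2\big)(\hbar+2\pi)\Big).\tag{2.7}$$
By (2.2) and (2.6), the right side converges locally uniformly for all $\hbar>0$ and $\min(1,\theta)\operatorname{Re}t>t_c$. This proves (a). We also obtain
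$$N(t,\hbar)=N(\theta t,\tilde\hbar),\qquad N(t,\hbar)=\frac{t^2/2-3\zeta_\hbar}{2\pi\hbar}+O(e^{-ct})\quad(t\to\infty).\tag{2.8}$$

In §§3–5 we assume that $\hbar$ is Diophantine.

## 3. A scattering identity

Put $Y=e^y$, $u=e^{x-y}$ and $v=e^{-x-2y}$, so that $uv=q^{-3/2}Y^{-3}$. We work in the algebra of formal power series in $u,v$, with $Y^{\pm1}$ adjoined.

The two ends of the tropical edge on which $e^y$ dominates are straightened by $\mathbb E(u)$ and $\mathbb E(v)$. Indeed, the identity $\mathbb E(q^{1/2}z)=(1+z)\mathbb E(q^{-1/2}z)$ gives
$$\begin{aligned}W_u&:=\mathbb E(u)^{-1}W\,\mathbb E(u)=e^y+e^{-x-y}+(q^{1/2}+q^{-1/2})e^{-2y}+e^{x-3y},\\ W_v&:=\mathbb E(v)\,W\,\mathbb E(v)^{-1}=e^y+e^{-x-4y}+(q^{1/2}+q^{-1/2})e^{-2y}+e^{x}.\end{aligned}$$
Let $\tau$ be the substitution $x\mapsto x+3y$, $y\mapsto y$. It is defined on series in the monomials $u^av^b$ with $a\le2b$, and $\tau(W_u)=W_v$. Put
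$$F(Y)=\exp\sum_{d,w\ge1}(-1)^{d(w-1)}\frac dw\,\frac{P_d(q^w)}{q^{w/2}-q^{-w/2}}\,Y^{-3dw}.$$
Then $F(e^{t/3})=e^{-if(t,\hbar)/3}$.

**Proposition 3.1.** *There is a series $G$ in the monomials $u^av^b$ with $0\le a\le2b$, with constant term $1$, such that*
$$\mathbb E(v)\,\mathbb E(u)\,G=\tau(G)\,F(Y).\tag{3.1}$$
*Moreover, $G^{-1}W_uG$ is a series $\Lambda(Y)=Y+O(Y^{-2})$ in $Y$ alone.*

We first recall Bousseau's scattering diagram [B1], drawn in a plane with coordinates $(s_1,s_2)$. A ray of class $\gamma=(r,d)\in\mathbb Z^2$ travels in the direction $(-r,d)$. It carries a scalar multiple $H$ of
$$z^\gamma=(-1)^{r+d+rd}\,e^{-r(x-y)-3dy}.$$
These elements realize the Lie algebra used in [B1].

The initial rays start at the points $(n,-n^2/2)$, $n\in\mathbb Z$. They have classes $w\gamma$, with $\gamma=\pm(1,n)$ and $w\ge1$, and carry $-z^{w\gamma}/\big(w(q^{w/2}-q^{-w/2})\big)$. When a path crosses a ray, its path-ordered product is multiplied on the left by $e^{\pm H}$. The sign is that of $\det(\text{path direction},\text{ray direction})$.

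Wherever nonparallel rays meet, outgoing rays are added so that the product around that point is trivial. Their classes are sums of incoming classes. Thus every point of a ray is the root of a finite tree whose leaves are initial rays.

The diagram is invariant under $(s_1,s_2)\mapsto(s_1+1,\,s_2-s_1-\frac12)$ combined with $\tau$. By Bousseau's main theorem [B1], its ray functions are determined by the intersection cohomology of moduli spaces of semistable objects, and their only poles in $q\neq0$ are roots of unity. Maulik and Shen [MS] proved that, for one-dimensional sheaves, the intersection Betti numbers do not depend on the Euler characteristic $\chi$. Together these results give the following statement.

**(S)** In each degree, for $s_2\gg0$, the vertical rays consist of one contribution
$$\frac{(-1)^dP_d(q^w)}{w(q^{w/2}-q^{-w/2})}\,z^{(0,wd)}$$
on the line $s_1=\chi/d-3/2$, for each $d,w\ge1$ and $\chi\in\mathbb Z$.

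As a check on the conventions, $\mathbb E(v)\mathbb E(u)=\mathbb E(u)e^H\mathbb E(v)$ to second order, with $H=(q^{-1}+1+q)Y^{-3}/(q^{1/2}-q^{-1/2})$. This agrees with $M_1=\mathbb P^2$.

*Proof of Proposition 3.1.* **Classes.** Define the weight of a ray at a point to be $d-rs_1$. It vanishes at the start of an initial ray and is additive at vertices. Along a ray it increases by $|r|$ times the horizontal distance travelled. So it is nonnegative.

Let $\mathcal C=\{d\ge0,\ d\ge r\}$. This is the monoid generated by the classes $(-1,0)$ and $(1,1)$ of $u$ and $v$. Every ray meeting the strip $0<s_1<1$ has class in $\mathcal C$. Indeed, a ray entering from the left has $r<0\le d$, a ray entering from the right has $0<r\le d$, and the other classes are sums of these.

**The lower boundary.** Let $h=s_2-\min_n(n^2/2-ns_1)$. On the strip, $h=\max(s_2,\ s_2+s_1-\frac12)$, which is nondecreasing along rays with class in $\mathcal C$. By periodicity, $h$ is nondecreasing along all rays.

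So all rays lie in $\{h\ge0\}$, and a tree with root on the broken line $\{h=0\}$ lies entirely on that line. Its vertices can only be corners of the line. A ray leaving a corner along the broken line would have a class excluded by the previous step. Hence, away from its corners, the broken line meets only the initial rays that form it.

In particular, each leaf travels a horizontal distance at least $\frac12$ before its first vertex. A tree of weight at most $K$ therefore has at most $2K$ leaves and horizontal extent at most $K$. So only finitely many rays have weight at most $K$ somewhere in a given vertical strip.

**The identity.** Fix an irrational $\epsilon\in(0,\frac12)$, and consider the region $\epsilon\le s_1\le1+\epsilon$, $h>0$. All rays meeting it have class in $\mathcal C$, since those entering from the right again have $0<r\le d$. Modulo any fixed degree in $u,v$, only finitely many of them contribute.

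Compare two paths from the upper left to the lower right of this region.

- The first goes down the left side, giving a product $G$. It then runs just above the broken line, except that it dips below the corner $(\frac12,0)$. This part gives $\mathbb E(v)\mathbb E(u)$.
- The second goes across the top and then down the right side. For each $d$ it crosses the vertical rays of exactly $d$ values of $\chi$, so the top gives $F(Y)$ by (S). The right side gives $\tau(G)$ by periodicity.

Consistency of the diagram gives (3.1). The classes occurring in both $G$ and $\tau(G)$ lie in $\mathcal C$, which is the condition $0\le a\le2b$.

**Diagonalization.** Put $\Lambda=G^{-1}W_uG$. By (3.1) and $\tau(W_u)=W_v$,
$$\tau(\Lambda)=F\Lambda F^{-1}.$$
Write $\Lambda=\sum_k\Lambda_k(Y)e^{kx}$, where each $\Lambda_k$ is a Laurent series in $Y^{-1}$. Conjugation by $F$ preserves the top degree of $\Lambda_k$, whereas $\tau$ shifts it by $3k$. Hence $\Lambda_k=0$ for $k\ne0$. ∎

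## 4. The solution along an edge

Put $X=e^x$ and $e_\nu(x)=e^{i\nu x/\hbar}$. For $|\lambda|>3$ put $m=t_\hbar(\lambda)/3$ and $\mu=e^m$, so that $|\mu|>1$. We identify a Laurent series $\phi(X)$ with the function $e_m(x)\phi(e^x)$. Then
$$e^{kx+jy}X^n=q^{-kj/2}(\mu q^{-n})^jX^{n+k}.\tag{4.1}$$

Let $\mathcal H_\rho$ be the space of series $\sum c_kX^k$ with $\sum|c_k|^2e^{2k\rho}<\infty$. On it, $\|u\|=e^\rho/|\mu|$ and $\|v\|=e^{-\rho}/|\mu|^2$. Thus $\mathbb E(u)^{\pm1}$ is bounded for $\rho<\operatorname{Re}m$, and $\mathbb E(v)^{\pm1}$ is bounded for $\rho>-2\operatorname{Re}m$.

**Lemma 4.1.** *There is a solution of $W\phi=\lambda\phi$ that is holomorphic and nowhere zero near $|X|=1$. It depends holomorphically on $1/\lambda$ in the disc $|1/\lambda|<1/3$.*

*Proof.* Consider the equation
$$V(X)=\lambda-X-\frac{q^{-1/2}X^{-1}}{V(qX)}.$$
Choose $r_0>1$ close to $1$ and a sufficiently thin annulus around $|X|=1$. The right side is a contraction on bounded holomorphic functions with $|V|\ge r_0$. Its fixed point satisfies $|V/\lambda-1|<1$. Write $\log(V/\lambda)=\sum V_kX^k$.

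We claim that $V_0=m-\log\lambda$ (see also [GRZZ]). Let $W_L$ be the compression to $1\le j\le L$ of the operator
$$(\psi_j)\mapsto\big(\psi_{j-1}+q^j\psi_j+q^{-j-1/2}\psi_{j+1}\big).$$
Then $\|W_L\|\le3$. Ratios of consecutive lower right minors of $\lambda-W_L$ satisfy the same recursion as $V(q^j)$. By contraction and equidistribution, $L^{-1}\log\det(1-W_L/\lambda)\to V_0$. Expanding the logarithm and using equidistribution again, the same limit equals $-\sum\operatorname{ct}W^k/(k\lambda^k)$. This proves the claim. It also identifies (1.1) with the mirror map of [WZH].

Now put $\phi=\exp\sum_{k\ne0}V_kX^k/(q^{-k}-1)$. The series converges by the Diophantine condition. We have $\mu\phi(X/q)=V(X)\phi(X)$, which gives $W\phi=\lambda\phi$. ∎

Put $a=\mathbb E(u)^{-1}\phi$ and $a'=\mathbb E(v)\phi$. Define
$$(Tc)_k=\mu^kq^{-k^2/2}c_k,\qquad (Jc)_k=\mu^kq^{-k^2/2}\,\overline{c_{-k}}.$$

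**Proposition 4.2.** *Let $\lambda>3$. Then $\phi\in\mathcal H_\rho$ for $-2m<\rho<m$, and $a\in\mathcal H_\rho$ for $-2m<\rho<4m$. After multiplying $\phi$ by a phase,*
$$\phi=J\phi,\qquad a'=Ja=F(\mu)\,T^3a.\tag{4.2}$$

*Proof.* First let $\lambda$ be large and complex, and expand in $\mathcal H_0[[\mu^{-1}]]$. The series $c=G^{-1}a$ satisfies $(\Lambda(\mu q^{-k})-\lambda)c_k=0$. For $k\ne0$, the first factor has leading term $(q^{-k}-1)\mu$. So $c$ is a constant $c_0$.

By (3.1), $a'=c_0F(\mu)\,\tau(G)1$. By (4.1), $\tau(G)1=T^3G1$. Hence $a'_k=F(\mu)(T^3a)_k$ as Laurent series in $\mu^{-1}$. Both sides are holomorphic for $|\lambda|>3$, so they agree there.

Now let $\lambda>3$. Since $a,a'\in\mathcal H_0$, this identity gives $a\in\mathcal H_{3m}$ and $a'\in\mathcal H_{-3m}$. From $\phi=\mathbb E(u)a=\mathbb E(v)^{-1}a'$ we get $\phi\in\mathcal H_\rho$ for $-2m<\rho<m$. The same then holds for $a$ and $a'$. Using the identity once more gives the stated range for $a$.

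The map $J$ is an antiunitary involution of $\mathcal H_{-m/2}$. It commutes with $e^y$ and exchanges $e^x$ with $e^{-x-y}$. So $\phi$ and $J\phi$ both solve
$$c_{k-1}+\mu^{-1}q^{k+1/2}c_{k+1}=(\lambda-\mu q^{-k})c_k.$$
The discrete Wronskian of two solutions has modulus $C\mu^k$. Both of our solutions tend to zero as $k\to+\infty$, so they are proportional. We may therefore arrange $J\phi=\phi$. Finally, $J\,\mathbb E(u)^{-1}J=\mathbb E(v)$ gives $a'=Ja$. ∎

The interval $(-2m,m)$ is exactly the projection of the tropical triangle $\{\max_jx_j\le m\}$ to the $x$-axis, without its endpoints.

## 5. Continuation through the corners

Let $\tilde W=\sum_je^{\theta x_j}$. Since $[\theta x,\theta y]=i\tilde\hbar$, this realizes $O_{\tilde\hbar}$ on the same Hilbert space. The operation
$$\psi^*(x)=e^{-ix^2/2\hbar}\,\overline{\psi(\bar x)}$$
fixes $x_1$ and exchanges $x_2$ with $x_3$. So it commutes with $W$ and $\tilde W$. We write $x=\rho+i\sigma$.

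### 5.1. Two model functions

Put $\kappa(s)=1/\Phi(s+i\pi+i\hbar/2)$. By (2.1),
$$\kappa(s-i\hbar)=(1-e^s)\kappa(s),\qquad \kappa(s-2\pi i)=(1-e^{\theta s})\kappa(s).\tag{5.1}$$
Its poles are simple and form the set $\Omega=\{i\hbar j+2\pi ij':j,j'\in\mathbb Z_{\ge0}\}$. For $\omega=i\hbar j+2\pi ij'$ put $D(\omega)=1/\big((q;q)_j(\tilde q;\tilde q)_{j'}\big)$. By (2.3), $D$ grows subexponentially.

**Lemma 5.1.**

1. *For $\operatorname{Re}s<0$, $\ \kappa(s)=\sum_{\omega\in\Omega}\overline{D(\omega)}\,e^{-i\omega s/\hbar}$.*
2. *For $\operatorname{Re}s>0$, $\ \kappa(s)$ equals $e^{is^2/2\hbar-(1+\theta)s/2}$ times an absolutely convergent power series in $e^{-s},e^{-\theta s}$.*
3. *$\operatorname{Res}_\omega\kappa=R\,D(\omega)$, where $R=\sqrt{\hbar/2\pi}\;e^{-3\pi i/4-i\zeta_\hbar/\hbar}$.*
4. *For almost every real $\sigma$ and every $\epsilon>0$, there are $\delta,C>0$ such that*
$$|\kappa(\rho+i\sigma+i\hbar k+2\pi il)|\le Ce^{\epsilon(|k|+|l|)}\qquad(|\rho|\le\delta,\ \ k,l\in\mathbb Z).$$

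*Proof.* Parts 1 and 2 follow from (2.1), (2.3) and (2.4).

By (5.1), part 3 reduces to $\omega=0$. The inversion formula in (2.1) gives
$$\kappa(s)\kappa(-s)(1-e^{-s})(1-e^{-\theta s})=\exp\tfrac i\hbar\Big(\tfrac12\big(s+i\pi+\tfrac{i\hbar}2\big)^2+\zeta_\hbar\Big).$$
Letting $s\to0$ shows that the square of the residue is $i\theta^{-1}e^{-2i\zeta_\hbar/\hbar}$. The residue is continuous in $\hbar>0$. At $\hbar=2\pi$ we have $\kappa(s)=\Phi(s)^{-1}/(1-e^s)$, and the residue is $-e^{i\pi/12}$. This fixes the sign.

For part 4, put $s=\rho+i\sigma$. By (5.1), the shifted value is $\kappa(s)$ times $|k|$ consecutive factors $(1-q^je^s)^{\pm1}$ and $|l|$ consecutive factors $(1-\tilde q^{\,j}e^{\theta s})^{\pm1}$. Apply Birkhoff's ergodic theorem to the integrable functions $z\mapsto\sup_{|\rho|\le\delta}\big(\pm\log|1-e^\rho z|\big)$ on the unit circle. Their means tend to $\pm\int\log|1-z|=0$ as $\delta\to0$. ∎

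The function $\kappa$ describes the two corners with $x=m$. For the corner with $x=-2m$ we use
$$\eta(x)=\frac1{2\pi iR}\int_\Gamma e^{ixs/\hbar+is^2/2\hbar}\,\kappa(s)\,ds.$$
Here $\Gamma$ is the line $e^{i\pi/4}\mathbb R$, oriented to the right and indented below $0$. The function $\eta$ is entire, and $|\eta(x)|\le Ce^{C|x|^2}$.

**Lemma 5.2.** *For $\rho>0$,*
$$\eta=\eta_++ie^{i\zeta_\hbar/\hbar}\,\eta_+^*,\qquad \eta_+(x)=\sum_{\omega\in\Omega}D(\omega)\,e^{i\omega^2/2\hbar+i\omega x/\hbar}.\tag{5.2}$$
*For every $\epsilon>0$,*
$$|\eta(x)|\le C_\epsilon e^{\epsilon|\sigma|}\cdot\begin{cases}\max(1,e^{\rho\sigma/\hbar}),&\rho\ge0,\\ e^{\rho\sigma/2\hbar+(1+\theta)\rho/4},&\rho\le0.\end{cases}\tag{5.3}$$

*Proof.* Let $x\ne0$ be real. Put $s_0=-x$ if $x>0$, and $s_0=-x/2$ if $x<0$. Choose $\sigma_0$ as in Lemma 5.1(4), and put $L_\pm=\sigma_0\pm n\hbar$. Deform $\Gamma$ into the path
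$$-\infty+iL_-\ \to\ s_0+iL_-\ \to\ s_0+iL_+\ \to\ +\infty+iL_+.$$
By parts 1, 2 and 4 of Lemma 5.1, the integrand on the horizontal pieces is $O(e^{-cn|\operatorname{Re}s-s_0|})$. These pieces therefore vanish as $n\to\infty$.

On the vertical piece, insert the series from part 1 or part 2. Truncated Fresnel integrals are bounded uniformly in the frequency, so we may pass to the limit term by term.

If $x>0$, the deformation crosses the poles in $\Omega$, which contribute $\eta_+$. The vertical piece contributes
$$\frac{\sqrt{2\pi\hbar}\,e^{i\pi/4}}{2\pi iR}\sum_\omega\overline{D(\omega)}\,e^{-i(x-\omega)^2/2\hbar}=ie^{i\zeta_\hbar/\hbar}\eta_+^*(x).$$
If $x<0$, no poles are crossed. We obtain $e^{-ix^2/4\hbar+(1+\theta)x/4}$ times an absolutely convergent power series in $e^{x/2},e^{\theta x/2}$.

Both expansions extend analytically to the corresponding half-planes. They give (5.3) for $|\rho|\ge\delta$, for any $\delta>0$. In the strip $|\rho|\le\delta$, the Phragmén–Lindelöf principle gives $|\eta|\le Ce^{\delta|\sigma|/\hbar}$. Take $\delta$ small. ∎

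### 5.2. Eigenfunctions

**Proposition 5.3.** *Let $t>t_*$, and define $\lambda,\tilde\lambda>3$ by $t_\hbar(\lambda)=t$ and $t_{\tilde\hbar}(\tilde\lambda)=\theta t$. If $N(t,\hbar)\in\mathbb Z+\frac12$, then $O_\hbar$ and $O_{\tilde\hbar}$ have a common eigenfunction, with eigenvalues $\lambda$ and $\tilde\lambda$.*

*Proof.* Put $m=t/3$, and apply §4 to $(\hbar,\lambda)$ and to $(\tilde\hbar,\tilde\lambda)$. The function
$$S(x)=e_m(x)\,\phi(e^x)\,\tilde\phi(e^{\theta x})$$
is holomorphic in the strip $-2m<\rho<m$. It solves $WS=\lambda S$ and $\tilde WS=\tilde\lambda S$, and so does $S^*$. These two functions are linearly independent, since $|S(i\sigma)|\asymp e^{-m\sigma/\hbar}$ and $|S^*(i\sigma)|\asymp e^{m\sigma/\hbar}$.

Index the pairs $(k,l)\in\mathbb Z^2$ by $\nu=m-i\hbar k-2\pi il$. Put $\alpha=k+\theta l$ and $\|\nu\|=|k|+\theta|l|$. Define
$$\mathsf p(\nu)=\phi_k\tilde\phi_l,\qquad \mathsf a(\nu)=a_k\tilde a_l,\qquad \mathsf a'(\nu)=a'_k\tilde a'_l,$$
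$$\mathsf F=e^{-\frac i3\left(f(t,\hbar)+f(\theta t,\tilde\hbar)\right)},\qquad \mathsf g(\nu)=e^{i(\nu^2-m^2)/2\hbar}=\mu^kq^{-k^2/2}\,\tilde\mu^l\tilde q^{-l^2/2}.$$
Then $S=\sum\mathsf p(\nu)e_\nu$ and $|\mathsf F|=1$. Proposition 4.2 gives
$$\overline{\mathsf p(\bar\nu)}=\mathsf g(\nu)^{-1}\mathsf p(\nu),\qquad \overline{\mathsf a(\bar\nu)}=\mathsf F\,\mathsf g(\nu)^2\mathsf a(\nu),\qquad \overline{\mathsf a'(\bar\nu)}=\mathsf F^{-1}\mathsf g(\nu)^{-4}\mathsf a'(\nu).\tag{5.4}$$
It also gives, for every $\epsilon>0$,
$$|\mathsf a(\nu)|\le Ce^{-m\alpha-(3m-\epsilon)\|\nu\|},\qquad |\mathsf a'(\nu)|\le Ce^{2m\alpha-(3m-\epsilon)\|\nu\|}.\tag{5.5}$$
All estimates below are uniform for bounded $\sigma$.

**Step 1: the left corner.** Define
$$\psi_L(x)=\sum_\nu\mathsf a'(\nu)\,e_\nu(x)\,\eta(x+2\nu).$$
We have $|e_\nu(x)|=e^{\alpha\rho-m\sigma/\hbar}$ and $x+2\nu=(\rho+2m)+i(\sigma-2\hbar\alpha)$. By (5.3) and (5.5), the general term is at most $Ce^{-(3m-\epsilon)\|\nu\|}$ times
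$$e^{|\alpha|(\rho+2m)}\quad\text{if }-2m\le\rho\le m,\qquad e^{\rho\sigma/2\hbar+(1+\theta)\rho/4}\quad\text{if }\rho\le-2m.$$
So $\psi_L$ is holomorphic for $\rho<m$, and
$$|\psi_L(x)|\le Ce^{\rho\sigma/2\hbar+(1+\theta)\rho/4}\qquad(\rho\le-2m).\tag{5.6}$$

Now let $-2m<\rho<m$, and put $\eta_\nu(x)=e_\nu(x)\eta_+(x+2\nu)$. By (2.3) and (4.1), $\eta_\nu=\mathbb E(v)^{-1}\tilde{\mathbb E}(\tilde v)^{-1}e_\nu$. Hence $\sum\mathsf a'(\nu)\eta_\nu=S$. By (5.2),
$$e_\nu(x)\,\eta(x+2\nu)=\eta_\nu(x)+ie^{i(\zeta_\hbar-2\nu^2)/\hbar}\,(\eta_{\bar\nu})^*(x).$$
Summing and using the third identity of (5.4), we get
$$\psi_L=S+\gamma_LS^*,\qquad \gamma_L=i\,e^{i(\zeta_\hbar-2m^2)/\hbar}\,\mathsf F.\tag{5.7}$$

**Step 2: the two right corners.** Define
$$\Psi(x)=\sum_\nu\mathsf a(\nu)\,e_\nu(x)\,\kappa(x-\nu).$$
For $-2m<\rho<m$ the series converges absolutely. There $e_\nu(x)\kappa(x-\nu)=\mathbb E(u)\tilde{\mathbb E}(\tilde u)e_\nu$, so $\Psi=S$. In terms of coefficients,
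$$\mathsf p(\nu)=\sum_{\omega\in\Omega}\overline{D(\omega)}\,e^{i\omega(\nu+\omega)/\hbar}\,\mathsf a(\nu+\omega).\tag{5.8}$$

For $\rho>m$, use Lemma 5.1(2) together with
$$e_\nu(x)e^{i(x-\nu)^2/2\hbar}=e^{i(x^2+\nu^2)/2\hbar},\qquad |e^{i\nu^2/2\hbar}|=e^{m\alpha}.$$
By (5.5) the series converges there too, and
$$|\Psi(x)|\le Ce^{-\rho\sigma/\hbar-(1+\theta)\rho/2}\qquad(\rho\ge m+1).\tag{5.9}$$

The terms of $\Psi$ have poles on the line $\rho=m$. The sum of their residues at a point $\nu$ is
$$\operatorname{res}(\nu)=R\sum_{\omega\in\Omega}D(\omega)\,e^{i\nu(\nu-\omega)/\hbar}\,\mathsf a(\nu-\omega).$$
Evaluate (5.8) at $\bar\nu$, conjugate, and apply the second identity of (5.4). This gives
$$\operatorname{res}(\nu)=R\,e^{im^2/\hbar}\,\mathsf F^{-1}\,\overline{\mathsf p(\bar\nu)}.$$
By the first identity of (5.4), the corresponding sum for $\Psi^*$ is
$$e^{-i\nu^2/2\hbar}\,\overline{\operatorname{res}(\bar\nu)}=\bar R\,e^{-3im^2/2\hbar}\,\mathsf F\;\overline{\mathsf p(\bar\nu)}.$$
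So all residues cancel in
$$\psi_R=\Psi+\gamma_R\Psi^*,\qquad \gamma_R=-\frac R{\bar R}\,e^{5im^2/2\hbar}\,\mathsf F^{-2}=-i\,e^{i(5m^2/2-2\zeta_\hbar)/\hbar}\,\mathsf F^{-2}.\tag{5.10}$$

The poles are dense on the line, so we must justify that $\psi_R$ continues across it. Take a rectangle $|\rho-m|\le\delta$, $|\sigma|\le\sigma_0$, where $\pm\sigma_0$ satisfy Lemma 5.1(4) and $\delta$ is small. The series converge uniformly on its boundary.

The term of index $\nu$ has $O((1+\|\nu\|)^2)$ poles in the rectangle. By (5.5) and the subexponential growth of $D$, each has residue $O(e^{-m\|\nu\|})$. So the residues are absolutely summable.

Apply Cauchy's formula term by term at a point inside the rectangle and off the line. The residue contributions cancel. Thus $\psi_R$ equals the Cauchy integral of its boundary values, which is holomorphic in the whole rectangle. Since $\sigma_0$ can be arbitrarily large, $\psi_R$ is holomorphic for $\rho>-2m$.

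**Step 3: matching.** By (5.7) and (5.10),
$$\frac{\gamma_R}{\gamma_L}=-e^{i(9m^2/2-3\zeta_\hbar)/\hbar}\,\mathsf F^{-3}=-e^{2\pi iN(t,\hbar)}=1.$$
So $\psi_L$ and $\psi_R$ glue to a nonzero entire function $\psi$. By analytic continuation it solves both difference equations.

By (5.6) and (5.9), $\psi$ has at most exponential growth in horizontal strips. For $\rho\ge m+1$ it satisfies
$$|\psi(x)|\le Ce^{-(1+\theta)\rho/2}\max\big(e^{-\rho\sigma/\hbar},\,e^{2\rho\sigma/\hbar}\big).$$
Together with (5.6), this shows that the four functions
$$\psi(x),\qquad e^{x/2}\psi(x),\qquad \psi(x-i\hbar/2),\qquad e^{-x/2}\psi(x+i\hbar/2)$$
are $O(e^{-\theta|x|/4})$ on $\mathbb R$.

Now shift contours in pairings with $\varphi\in\mathcal D$. By Lemma 2.1 we obtain $\psi\in\mathcal Q$, and we also obtain $\langle\psi,W\varphi\rangle=\lambda\langle\psi,\varphi\rangle$. Hence $O_\hbar\psi=\lambda\psi$. The bounds on $\psi$ are invariant under $(x,\hbar)\mapsto(\theta x,\tilde\hbar)$, so $O_{\tilde\hbar}\psi=\tilde\lambda\psi$ as well. ∎

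## 6. The quantum oscillatory integral

**Proposition 6.1.** *For every $\hbar>0$, as $\epsilon\downarrow0$,*
$$2\pi\hbar\operatorname{Tr}O_\hbar^{-\epsilon}\le\frac9{\epsilon^2}-\zeta_\hbar-2\zeta(2)+O(\epsilon).$$

*Proof.* Use the canonical pair $s=x-y$, $p=(x+y)/2$, and put $U(s)=\Phi(s)e^{is^2/4\hbar}$. Define positive self-adjoint operators (compare [KM])
$$H_1=\Phi(s)\,e^y\,\Phi(s)^{-1}=U(s)\,e^p\,U(s)^{-1},\qquad H_2=e^{-2p}.$$
By (2.1), $|\Phi(s-i\hbar/2)|^{-2}=1+e^s$ for real $s$. So for $\varphi\in\mathcal D$,
$$\|H_1^{1/2}\varphi\|^2=\|\Phi(s-i\hbar/2)^{-1}e^{y/2}\varphi\|^2=\|e^{y/2}\varphi\|^2+\|e^{x/2}\varphi\|^2.$$
Thus the form of $O_\hbar$ is a restriction of the form sum of $H_1$ and $H_2$.

The Golden–Thompson inequality [Si, Ch. 8] holds for form sums, by Kato's product formula [Ka]. Together with min–max it gives
$$\operatorname{Tr}e^{-\beta O_\hbar}\le\big\|e^{-\beta H_2/2}e^{-\beta H_1/2}\big\|_{\rm HS}^2=\frac1{(2\pi\hbar)^2}\iint|\hat U(\xi)|^2\,e^{-\beta(e^p+e^{-2p-2\xi})}\,dp\,d\xi.$$
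Here $\hat U(\xi)=\int U(s)e^{-i\xi s/\hbar}ds$, as a distribution. For small $\delta>0$, the function $U$ is bounded and holomorphic in $-\delta\le\operatorname{Im}s\le0$, and $U(\cdot-i\delta)\in L^2$. The Fourier transform of the latter function is $e^{\delta\xi/\hbar}\hat U(\xi)$. In particular $\hat U$ is locally square integrable.

Multiply by $\beta^{\epsilon-1}/\Gamma(\epsilon)$ and integrate over $\beta$. Then use
$$\int_{\mathbb R}(e^p+e^{-2p-2\xi})^{-\epsilon}dp=e^{2\epsilon\xi/3}\,\frac{\Gamma(\epsilon/3)\Gamma(2\epsilon/3)}{3\Gamma(\epsilon)}$$
and Plancherel's theorem. We obtain
$$2\pi\hbar\operatorname{Tr}O_\hbar^{-\epsilon}\le\frac{\Gamma(\epsilon/3)\Gamma(2\epsilon/3)}{3\Gamma(\epsilon)}\int_{\mathbb R}|U(s-i\hbar\epsilon/3)|^2ds.\tag{6.1}$$
The first factor is $\frac3{2\epsilon}-\frac{\zeta(2)}3\epsilon+O(\epsilon^2)$.

To evaluate the integral, we compare it with its tropical limit. Write $U=e^{i\vartheta}$ and
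$$-\hbar\,\vartheta'(s)=\tfrac12|s|+\Delta(s).$$
By (2.1), (2.2) and Cauchy's estimates, $\Delta$ decays exponentially, and so does $\vartheta'''$ in a strip around $\mathbb R$. Moreover $\hbar\vartheta(s)+s|s|/4$ tends to $0$ at $-\infty$ and to $-\zeta_\hbar$ at $+\infty$. Hence
$$\int_{\mathbb R}\Delta(s)\,ds=\zeta_\hbar .$$
This is the quantum form of the corner integral of [FWZ]. By Taylor's formula, the integral in (6.1) equals
$$\int_{\mathbb R}e^{-\frac{2\epsilon}3\left(|s|/2+\Delta(s)\right)}\big(1+O(\epsilon^3e^{-c|s|})\big)\,ds=\frac6\epsilon-\frac{2\epsilon}3\zeta_\hbar+O(\epsilon^2).$$
Multiplying the two expansions proves the claim. ∎

## 7. Proof of parts (b)–(d)

Call $\hbar$ *good* if $N(t,\hbar)<\frac12$ for some $t>t_*(\hbar)$. By part (a) and (2.8), the set of good values is open and invariant under $\hbar\mapsto\tilde\hbar$.

**Step 1: good Diophantine values.** We treat $\hbar$ and $\tilde\hbar$ together, so we may assume $\hbar\le2\pi$. For each $n\ge0$, the equation $N=n+\frac12$ has a largest solution $t_n^\circ>t_*$. Proposition 5.3 gives common eigenfunctions $\psi_n$, whose eigenvalues $\lambda_n^\circ$ for $O_\hbar$ are distinct.

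By (1.1) and (2.8),
$$\log\lambda_n^\circ=E(n+\tfrac12)+O(e^{-c\sqrt n}),\qquad E(s)=\tfrac13\sqrt{4\pi\hbar s+6\zeta_\hbar}.$$
The function $e^{-\epsilon E(s)}$ is convex, and its derivative at $0$ is $O(\epsilon)$. So the midpoint rule gives
$$\sum_{n\ge0}(\lambda_n^\circ)^{-\epsilon}=\int_0^\infty e^{-\epsilon E(s)}ds+O(\epsilon)=\frac1{2\pi\hbar}\Big(\frac9{\epsilon^2}-3\zeta_\hbar\Big)+O(\epsilon).$$
Subtracting this from Proposition 6.1, we get
$$\limsup_{\epsilon\downarrow0}\Big(\operatorname{Tr}O_\hbar^{-\epsilon}-\sum_{n}(\lambda_n^\circ)^{-\epsilon}\Big)\le\frac{2(\zeta_\hbar-\zeta(2))}{2\pi\hbar}=\frac{\hbar}{24\pi}<1.$$
Any further eigenvalue, counted with multiplicity, would contribute $1$ to the left side. Hence the $\psi_n$ form an orthogonal basis of $L^2(\mathbb R)$. They therefore give the full spectra of both $O_\hbar$ and $O_{\tilde\hbar}$.

By Proposition 5.3 again, $t_n^\circ$ is the only zero of $N-n-\frac12$ in $(t_*,\infty)$. This function takes a negative value and tends to $+\infty$. So it is negative before $t_n^\circ$ and positive after it. In particular the $t_n^\circ$ increase with $n$, and $\lambda_n^\circ=\lambda_n$. This proves (b)–(d) for $\hbar$ and $\tilde\hbar$.

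**Step 2: limits.** Let $\hbar>0$ lie in the closure of the good set. It is a limit of good Diophantine values. By Lemma 2.1 the eigenvalues converge, so (d) holds at $\hbar$.

Since $\lambda_n(\hbar)>3$ and $\lambda_n(\tilde\hbar)>3$, part (d) gives $t_n>t_*(\hbar)$. Continuity of $N$ then gives (b). It also shows that $N\le n+\frac12$ on $(t_*,t_n)$ and $N\ge n+\frac12$ on $(t_n,\infty)$.

As $N$ is analytic and nonconstant in $t$, part (c) follows. Taking $n=0$ shows that $\hbar$ is good. So the good set is both open and closed in $(0,\infty)$, and the theorem holds on it.

**Step 3: the value $2\pi$ is good.** At $\hbar=2\pi$, summing residues gives
$$\log\Phi(s)=-\frac i{2\pi}\Big(\operatorname{Li}_2(e^s)+s\log(1-e^s)\Big)\qquad(\operatorname{Re}s<0).$$
Insert this into (2.7). The terms linear in $j-\frac{d^2+1}2$ cancel by Poincaré duality. We obtain
$$4\pi^2N(t,2\pi)=\tfrac12t^2-\pi^2-(1-t\partial_t)f_0(-e^{-t}).$$
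Also $t_{2\pi}(\lambda)=3\log\lambda-A(z)$ with $z=-\lambda^{-3}$. So at $t=t_{2\pi}(\lambda)$ we have $-e^{-t}=ze^{A(z)}$, and (2.5) applies.

Take $\lambda=10$, so that $t>t_*=t_{2\pi}(3)$. Since $(3k)!/k!^3\le27^k$ and $\sum_{j=k+1}^{3k-1}j^{-1}<\log3$,
$$|A|,\ |zA'|<0.03,\qquad |B|,\ |zB'|<0.1.$$
Hence $t<7$, and both $|f_0|$ and $|\partial_tf_0|$ are less than $0.11$. Therefore
$$4\pi^2N<24.5-9.8+0.88<2\pi^2,$$
so $2\pi$ is good.

Since $(0,\infty)$ is connected, every $\hbar>0$ is good. This completes the proof of the theorem. ∎
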